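\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\def\Z{\mathbf{Z}}
\def\R{\mathbf{R}}
\def\F{\mathbf{F}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Corner-free sets from lattices]{Corner-free sets from lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Call a subset of $\Z^2$ \emph{corner-free} if it never contains all three of $(x,y)$, $(x+d,y)$, $(x,y+d)$ with $d \neq 0$. For every $N \geq 2$ we construct a corner-free set $A \subset [N]^2$ with $\# A \gg (\log N)^{1/4}\, 2^{-c\sqrt{\log_2 N}} N^2$, where $c = 2\sqrt{\log_2 \frac{4}{3}} = 1.288\dots$. This divides the best previous constant, due to Green, by $\sqrt{2}$. The construction works in every finite abelian group, and in particular gives corner-free subsets of $\F_2^r \times \F_2^r$ of size $(2\sqrt{3})^{r - o(r)}$.
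\end{abstract}
\maketitle

Let $G$ be an abelian group of order $N \geq 2$ which can be generated by $r$ elements, and let $n \geq r + 2$ be an integer. Corner-free subsets of $G^2$ are defined just as in $\Z^2$. We will find one, $A$, with
\begin{equation}\label{main}
\# A \gg n^{1/2} \Big(\frac{\sqrt{3}}{2}\Big)^n \delta N^2, \qquad \text{where } \delta := \min\Big(\frac{1}{n}, N^{-2/n}\Big),
\end{equation}
and at the end we will specialise to $G = \Z/N\Z$. Implied constants are absolute unless indicated by a subscript.

Write $B$ for the closed unit ball of $\R^n$ in the Euclidean norm $\Vert \cdot \Vert$, and $\omega$ for its volume. Put $\rho := 3 - 3/n$ and
\[ \Omega := \big\{ (u,v) \in \R^n \times \R^n : \ u,\, v,\, u + v \in B, \ \ \rho - \delta \leq \Vert u - v \Vert^2 \leq \rho \big\}. \]
Given a lattice $\Lambda \subset \R^n$, say that a point of $B$ is \emph{lone} if no other point of $B$ is congruent to it modulo $\Lambda$. Let $\Omega'$ consist of those $(u,v) \in \Omega$ for which $u$, $v$ and $u + v$ are all lone. We show below that there are a lattice $\Lambda$ of covolume $16\omega$ and a homomorphism $\phi$ from $G$ to the torus $T := \R^n/\Lambda$ such that
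\begin{equation}\label{lone}
\vol (\Omega') \geq \tfrac{2}{3} \vol (\Omega)
\end{equation}
and
\begin{equation}\label{separated}
\text{if $d \neq 0$, then every $b \in \R^n$ with $b + \Lambda = \phi(d)$ has $\Vert b \Vert^2 > \delta$.}
\end{equation}
Take these for granted for the moment. For $\xi, \eta \in T$, define $A_{\xi,\eta}$ to be the set of $(x,y) \in G^2$ for which some $(u,v) \in \Omega'$ satisfies $u + \Lambda = \phi(x) + \xi$ and $v + \Lambda = \phi(y) + \eta$.

Each $A_{\xi,\eta}$ is corner-free. To see this, let $(x,y)$, $(x+d,y)$ and $(x,y+d)$ all belong to it. A coset of $\Lambda$ contains at most one lone point, so the three corresponding elements of $\Omega'$ have the form $(u,v)$, $(u',v)$ and $(u,v')$. The points $u' + v$ and $u + v'$ are also lone, and both lie in the coset $\phi(x + y + d) + \xi + \eta$. They are therefore equal. Thus $b := u' - u = v' - v$ is a representative of $\phi(d)$. With $a := u - v$ we have $u' - v = a + b$ and $u - v' = a - b$, so each of $\Vert a \Vert^2$, $\Vert a + b \Vert^2$, $\Vert a - b \Vert^2$ lies in $[\rho - \delta, \rho]$. Hence
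\[ 2 \Vert b \Vert^2 = \Vert a + b \Vert^2 + \Vert a - b \Vert^2 - 2 \Vert a \Vert^2 \leq 2\delta, \]
and \eqref{separated} forces $d = 0$.

Next we count. Reduction modulo $\Lambda$ maps $\Omega'$ injectively into $T^2$. If $\xi$ and $\eta$ are chosen independently and uniformly at random, then any given $(x,y)$ lies in $A_{\xi,\eta}$ with probability $\vol(\Omega')/(16\omega)^2$. By \eqref{lone}, some $A = A_{\xi,\eta}$ therefore has $\# A \gg \omega^{-2} \vol(\Omega) N^2$. So \eqref{main} will follow from the estimate
\begin{equation}\label{volume}
\vol(\Omega) \gg n^{1/2} \Big(\frac{\sqrt{3}}{2}\Big)^n \delta \omega^2 .
\end{equation}

To prove \eqref{volume}, substitute $s = u + v$ and $t = u - v$, so that $du\, dv = 2^{-n} ds\, dt$. Suppose that
\[ \rho - \delta \leq \Vert t \Vert^2 \leq \rho, \qquad s \in B, \qquad |\langle s, t \rangle| \leq \frac{\Vert t \Vert}{2n}. \]
Then $\Vert s \pm t \Vert^2 \leq 1 + \rho + \sqrt{3}/n \leq 4$, which means that $u, v \in B$ and so $(u,v) \in \Omega$. Since $n \geq 3$ and $\rho - \delta \geq 3 - 4/n$, the admissible $t$ form a set of volume
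\[ \big(\rho^{n/2} - (\rho - \delta)^{n/2}\big) \omega \geq \frac{n\delta}{2} \Big(3 - \frac{4}{n}\Big)^{n/2 - 1} \omega \gg 3^{n/2} n \delta \omega . \]
For each such $t$, the admissible $s$ form a central slab of $B$ of width $1/n$. Its volume is
\[ \omega \, \frac{\int_{-1/(2n)}^{1/(2n)} (1 - \tau^2)^{(n-1)/2}\, d\tau}{\int_{-1}^{1} (1 - \tau^2)^{(n-1)/2}\, d\tau} \gg n^{-1/2} \omega, \]
because the numerator is $\gg 1/n$ and the denominator is at most $\int_{\R} e^{-(n-1)\tau^2/2}\, d\tau \ll n^{-1/2}$. Multiplying the two volumes and the factor $2^{-n}$ gives \eqref{volume}.

It remains to find $\Lambda$ and $\phi$. We use the Minkowski--Hlawka theorem \cite{hlawka, siegel}, in the following form. If $n \geq 2$, if $V, \varepsilon > 0$, and if $h : \R^n \to [0,\infty)$ is bounded, compactly supported and Riemann integrable, then some lattice $\Lambda \subset \R^n$ of covolume $V$ satisfies
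\[ \sum_{\lambda \in \Lambda \setminus \{0\}} h(\lambda) < \frac{1}{V} \int_{\R^n} h + \varepsilon . \]
We apply this to $h = h_1 + h_2$, where
\[ h_1(\lambda) := \frac{1}{\vol(\Omega)} \int_{\Omega} \big( 1_B(u + \lambda) + 1_B(v + \lambda) + 1_B(u + v + \lambda) \big)\, du\, dv \]
and, writing $\ord(d)$ for the order of $d$,
\[ h_2(\lambda) := \sum_{d \in G \setminus \{0\}} \ord(d)^{-n}\, 1_{\Vert \lambda \Vert \leq \ord(d) \sqrt{\delta}} . \]
The function $h_1$ is continuous, is supported on $2B$ and has integral $3\omega$. The function $h_2$ is a finite linear combination of indicator functions of balls, with integral $(N-1) \delta^{n/2} \omega \leq \omega$. Taking $V = 16\omega$ and $\varepsilon = \frac{1}{12}$, we obtain a lattice $\Lambda$ with
\begin{equation}\label{lattice}
\sum_{\lambda \in \Lambda \setminus \{0\}} \big( h_1(\lambda) + h_2(\lambda) \big) < \frac{1}{3}.
\end{equation}
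If $(u,v) \in \Omega \setminus \Omega'$, then one of $u + \lambda$, $v + \lambda$, $u + v + \lambda$ lies in $B$ for some $\lambda \in \Lambda \setminus \{0\}$. Consequently $\vol(\Omega \setminus \Omega') \leq \vol(\Omega) \sum_{\lambda \neq 0} h_1(\lambda)$, and \eqref{lone} follows from \eqref{lattice}.

With $\Lambda$ fixed, choose $\phi$ uniformly at random from the finite group $\Hom(G,T)$. Let $d \in G$ have order $m \geq 2$. Since $T \cong (\R/\Z)^n$ and characters of a subgroup of $G$ extend to $G$, evaluation at $d$ is a homomorphism from $\Hom(G,T)$ \emph{onto} $m^{-1}\Lambda/\Lambda$. Thus $\phi(d)$ is uniformly distributed on this group, which has $m^n$ elements. The probability that \eqref{separated} fails for this $d$ is therefore at most
\[ m^{-n} \, \# \{ \lambda \in \Lambda : \Vert \lambda \Vert \leq m \sqrt{\delta} \} = m^{-n} + m^{-n} \sum_{\lambda \in \Lambda \setminus \{0\}} 1_{\Vert \lambda \Vert \leq m \sqrt{\delta}} . \]
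As $G$ is a product of at most $r$ cyclic groups, it has at most $m^r$ elements of order $m$. Summing over $d$, and using $n \geq r + 2$ and \eqref{lattice}, we find that \eqref{separated} fails with probability at most
\[ \sum_{m \geq 2} m^{r - n} + \sum_{\lambda \in \Lambda \setminus \{0\}} h_2(\lambda) < \Big(\frac{\pi^2}{6} - 1\Big) + \frac{1}{3} < 1. \]
So a suitable $\phi$ exists, and the proof of \eqref{main} is complete.

Finally, take $G = \Z/N\Z$ and $r = 1$, and identify $G$ with $[N]$. A corner in $[N]^2$ has $0 < |d| < N$ and so remains a corner modulo $N$. Hence $A$ is also corner-free as a subset of $[N]^2$. Put
\[ L := \log_2 N, \qquad \gamma := \log_2 \tfrac{4}{3}, \qquad n := \big\lceil 2 \sqrt{L/\gamma} \big\rceil, \]
noting that $n \geq 4$. Then $(\sqrt{3}/2)^n = 2^{-\gamma n/2} \gg 2^{-\sqrt{\gamma L}}$. Also $N^{-2/n} \geq 2^{-\sqrt{\gamma L}}$ and $1/n \gg 2^{-\sqrt{\gamma L}}$, so that $\delta \gg 2^{-\sqrt{\gamma L}}$. Substituting into \eqref{main}, we arrive at
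\[ \# A \gg (\log N)^{1/4}\, 2^{-c \sqrt{\log_2 N}} N^2, \qquad c = 2\sqrt{\log_2 \tfrac{4}{3}} = 1.288\dots, \]
for every $N \geq 2$. \vspace*{7pt}

\emph{Remark 1.} Behrend's construction \cite{behrend} gives corner-free sets of density $2^{-(c + o(1))\sqrt{\log_2 N}}$ with $c = 2\sqrt{2} = 2.828\dots$. Linial and Shraibman \cite{linial-shraibman} lowered this to $2.402\dots$, and Green \cite{green} to $2\sqrt{2\log_2 \frac{4}{3}} = 1.822\dots$. Hunter \cite{hunter} moved Green's argument to the torus, in the manner of Green and Wolf \cite{green-wolf}, and obtained the factor $(\log N)^{1/4}$ with the same $c$. The recent improvements to Behrend's bound for progressions \cite{ehps, elsholtz-roth} reach only $2.606\dots$.

The plan of excluding carries and then placing $u - v$ on a sphere is Green's, and the thin shell and random translation are used as in \cite{hunter}. Both papers work in effect with $\Lambda = \Z^n$ and representatives in a cube, where two random points add without a carry with probability $(3/4)^n$. This cannot be improved one digit at a time \cite[Proposition 2.1]{dss}. Our gain comes from replacing the cube by a ball and $\Z^n$ by a Minkowski--Hlawka lattice, which raises the probability to $(3/4)^{n/2}$ up to a factor $O(\sqrt{n})$. For typical $(u,v) \in \Omega$, the vectors $u$, $v$, $-u-v$ are nearly of unit length and at mutual angles close to $2\pi/3$. This configuration was used by Gowers and Janzer \cite{gowers-janzer} to build Ruzsa--Szemer\'edi graphs on random points of a sphere. \vspace*{7pt}

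\emph{Remark 2.} For $G = \F_p^r$, take $n = r + 2$ in \eqref{main}. Then $N^{-2/n} \geq p^{-2}$, and we get a corner-free set with
\[ \# A \gg_p r^{-1/2} \Big( \frac{\sqrt{3}}{2}\, p^2 \Big)^r . \]
The base is $3.464\dots$ for $p = 2$ and $7.794\dots$ for $p = 3$, improving on the values $39^{1/3} = 3.391\dots$ and $7$ of Christandl, Fawzi, Ta and Zuiddam \cite{cftz}. By the theorem of Ellenberg and Gijswijt \cite{ellenberg-gijswijt}, a subset of $\F_p^r$ with no three-term progression has density at most $J_p^r$, where $J_p \to 0.841\dots$ as $p \to \infty$ (see \cite{bccgnsu}). Since $\sqrt{3}/2 = 0.866\dots$, it follows that for every large $p$, corner-free sets can be exponentially denser than any progression-free set. \vspace*{7pt}

\emph{Remark 3.} No other choice of lattice or of representatives improves the base $\sqrt{3}/2$. Indeed, let $\Lambda \subset \R^n$ be any lattice, of covolume $V$, and let $X, Y, Z \subset \R^n$ be measurable sets, each meeting every coset of $\Lambda$ at most once. Each has volume at most $V$. The sharp form of Young's inequality \cite{beckner, brascamp-lieb} states that for nonnegative $f_1, f_2, f_3$ on $\R^n$,
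\[ \iint f_1(u) f_2(v) f_3(u+v)\, du\, dv \leq \Big(\frac{\sqrt{3}}{2}\Big)^n \Vert f_1 \Vert_{3/2} \Vert f_2 \Vert_{3/2} \Vert f_3 \Vert_{3/2}. \]
Therefore the pairs $(u,v) \in X \times Y$ with $u + v \in Z$ occupy a proportion at most $(\sqrt{3}/2)^n$ of $(\R^n/\Lambda)^2$.

This limits only the step that excludes carries. It does not cover constructions which tolerate some wrap-around, as those of \cite{ehps, elsholtz-roth} do for progressions. We have not been able to decide whether our value of $c$ is optimal, or whether a density of $2^{-o(\sqrt{\log N})}$ is attainable. In the other direction, Jaber, Liu, Lovett, Ostuni and Sawhney \cite{jllos} have shown that corner-free subsets of $[N]^2$ have density at most $\exp(-(\log N)^{\Omega(1)})$.

\begin{thebibliography}{99}

\bibitem{beckner} W.~Beckner, \emph{Inequalities in Fourier analysis,} Ann. of Math. \textbf{102} (1975), 159--182.

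\bibitem{behrend} F.~A.~Behrend, \emph{On sets of integers which contain no three terms in arithmetical progression,} Proc. Nat. Acad. Sci. U.S.A. \textbf{32} (1946), 331--332.

\bibitem{bccgnsu} J.~Blasiak, T.~Church, H.~Cohn, J.~A.~Grochow, E.~Naslund, W.~F.~Sawin and C.~Umans, \emph{On cap sets and the group-theoretic approach to matrix multiplication,} Discrete Analysis 2017:3.

\bibitem{brascamp-lieb} H.~J.~Brascamp and E.~H.~Lieb, \emph{Best constants in Young's inequality, its converse, and its generalization to more than three functions,} Adv. Math. \textbf{20} (1976), 151--173.

\bibitem{cftz} M.~Christandl, O.~Fawzi, H.~Ta and J.~Zuiddam, \emph{Larger corner-free sets from combinatorial degenerations,} ITCS 2022, arXiv:2111.08262.

\bibitem{dss} P.~Diaconis, X.~Shao and K.~Soundararajan, \emph{Carries, group theory, and additive combinatorics,} arXiv:1309.0434.

\bibitem{ellenberg-gijswijt} J.~S.~Ellenberg and D.~Gijswijt, \emph{On large subsets of $\F_q^n$ with no three-term arithmetic progression,} Ann. of Math. \textbf{185} (2017), 339--343.

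\bibitem{ehps} C.~Elsholtz, Z.~Hunter, L.~Proske and L.~Sauermann, \emph{Improving Behrend's construction: sets without arithmetic progressions in integers and over finite fields,} arXiv:2406.12290.

\bibitem{elsholtz-roth} C.~Elsholtz and A.~Roth, \emph{A tower of reducible sets and new lower bounds for three-term progression-free sets in $\F_p^n$ and in the integers,} arXiv:2611.40206.

\bibitem{gowers-janzer} W.~T.~Gowers and B.~Janzer, \emph{Generalizations of the Ruzsa--Szemer\'edi and rainbow Tur\'an problems for cliques,} arXiv:2003.02754.

\bibitem{green} B.~Green, \emph{Lower bounds for corner-free sets,} New Zealand J. Math. \textbf{51} (2021), 1--2.

\bibitem{green-wolf} B.~Green and J.~Wolf, \emph{A note on Elkin's improvement of Behrend's construction,} in Additive Number Theory, Springer, New York, 2010, 141--144.

\bibitem{hlawka} E.~Hlawka, \emph{Zur Geometrie der Zahlen,} Math. Z. \textbf{49} (1943), 285--312.

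\bibitem{hunter} Z.~Hunter, \emph{Corner-free sets via the torus,} arXiv:2209.10012.

\bibitem{jllos} M.~Jaber, Y.~P.~Liu, S.~Lovett, A.~Ostuni and M.~Sawhney, \emph{Quasipolynomial bounds for the corners theorem,} arXiv:2504.07006.

\bibitem{linial-shraibman} N.~Linial and A.~Shraibman, \emph{Larger corner-free sets from better NOF exactly-$N$ protocols,} Discrete Analysis 2021:19.

\bibitem{siegel} C.~L.~Siegel, \emph{A mean value theorem in geometry of numbers,} Ann. of Math. \textbf{46} (1945), 340--347.

\end{thebibliography}
\end{document}
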